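\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem, esint}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\td}[1]{\widetilde{#1}}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wh}{Wh}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Claim}[equation]{Claim}

\numberwithin{equation}{section}

\title{A fibration theorem for intermediate Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

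\begin{abstract}
We prove that a closed $n$-manifold, $n\geq5$, that collapses to a smooth manifold with its $k$-th intermediate Ricci curvature bounded below admits an approximate fibration over the limit, provided that $2k<n$.
Nothing is assumed about sectional curvature or local covers, and the statement is false for $k\geq\lfloor n/2\rfloor+2$.
In the almost nonnegatively curved case with infinite fundamental group, the Euler characteristic vanishes and, for $n\geq6$, a finite cover fibers smoothly over the circle.
The same method shows that open manifolds with $\Ric_k\geq0$ and Euclidean volume growth or sublinear diameter growth have tame ends.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the topology of collapse rests on the fibration theorems of Fukaya~\cite{Fukaya} and Yamaguchi~\cite{Yamaguchi}.
Yamaguchi proved that a closed manifold with $\sec\geq-1$ that is Gromov--Hausdorff close to a fixed smooth manifold fibers over it, and that a finite cover of an almost nonnegatively curved manifold $M$ fibers over a torus of dimension $b_1(M)$.
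Anderson~\cite{AndersonHausdorff} showed that both statements fail for Ricci curvature.
The fibration theorems for collapse under a lower Ricci bound therefore include a local regularity hypothesis, such as noncollapsed local covers~\cite{HuangKongRongXu} or a generalized Reifenberg condition~\cite{HuangHuang}; see~\cite{HuangHuangWangZhu,Wang} for the most recent results.

The intermediate Ricci curvatures $\Ric_k$ interpolate between sectional curvature ($k=1$) and Ricci curvature ($k=n-1$), and a basic problem is to decide which theorems about the former survive for $k\geq2$.
Reiser--Wraith~\cite{ReiserWraith} showed that Gromov's Betti number bound fails for $k\geq\lfloor n/2\rfloor+2$, and Reiser--Zarei~\cite{ReiserZarei} recently proved a vanishing theorem for local Betti numbers under a lower volume bound.
To our knowledge, no fibration theorem for collapse was known under a lower bound on $\Ric_k$ alone, for any $k\geq2$.

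In this note we prove such a theorem for all $k<n/2$.
Its conclusion is that the manifold admits an approximate fibration over the limit, which gives the usual homotopy-theoretic consequences of a bundle structure.
We obtain a smooth bundle only when the base is a circle and a Whitehead group vanishes.
The range of $k$ is optimal up to one value in odd dimensions and two values in even dimensions, which we leave open.

Here is an outline of the argument.
Near a smooth limit, distance functions come in pairs $d_A,d_B$ whose sum is almost constant.
For $k=1$, Toponogov's theorem then rules out critical points; for $k\geq2$ we bound their indices instead.
We add to $-d_A$ a small upper envelope of the negative of the excess.
Where the envelope touches this function, $d_A$ is regular.
Everywhere else the envelope is so convex on $(k+1)$-planes that it outweighs the error in the Hessian comparison.
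After mollification we obtain two Morse functions close to $d_A$, one with indices at most $k$ and one with indices at least $n-k$.
If $2k<n$, then general position turns their gradient flows into a substitute for the isotopy lemma of Grove--Shiohama~\cite{GroveShiohama}, and all our results follow from it.

Several ingredients are borrowed.
The use of a concave modulus of continuity to gain a definite second derivative is due to Ishii--Lions~\cite{IshiiLions}.
The mollification of partially convex functions goes back to Greene--Wu~\cite{GreeneWu} and Wu~\cite{Wu}, and was applied to $\Ric_k$ by Shen~\cite{Shen}.
As in the treatment of arrival functions by Bamler--Schulze--Wang~\cite{BamlerSchulzeWang}, we control the Hessian of the mollified function only at its critical points and then perturb it to a Morse function.
The general position step is a form of Stallings' engulfing argument, and the passage to approximate fibrations, bundles and collars uses theorems of Chapman~\cite{Chapman}, Farrell~\cite{Farrell} and Siebenmann~\cite{SiebenmannThesis,SiebenmannTotal}.

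\section{Statement of the results}

All Riemannian manifolds are smooth, connected and of positive dimension.
We write $\Ric_k\geq c$ if $\sum_{i=1}^k\sec(v,e_i)\geq c$ for all orthonormal vectors $v,e_1,\ldots,e_k$.
This implies $\Ric\geq(n-1)c/k$.

We call a continuous map $f:M\to N$ an \emph{$\eps$-submetry} if the following holds for all $x,x'\in M$ and $y\in N$:
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item if $d(x,x')\leq1$, then $d(f(x),f(x'))\leq d(x,x')+\eps$;
\item if $d(f(x),y)\leq1$, then there is an $x''\in M$ with $d(f(x''),y)\leq\eps$ and $d(x,x'')\leq d(f(x),y)+\eps$.
\end{enumerate}
If $M,N$ are closed and $d_{GH}(M,N)<\eps$ is small, then there is a $C(N)\eps$-submetry $M\to N$.
To get one, embed $N$ in a Euclidean space, average a Gromov--Hausdorff approximation with a partition of unity, and project back to $N$.

A map $f:M\to N$ is a \emph{$\delta$-fibration} if for every space $X$, every map $h:X\to M$ and every homotopy $H_t:X\to N$ with $H_0=f\circ h$ there is a homotopy $\td H_t:X\to M$ with $\td H_0=h$ and $d(f\circ\td H_t,H_t)<\delta$.
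It is an \emph{approximate fibration} if it is a $\delta$-fibration for every $\delta>0$.

\begin{Theorem}[Fibration theorem]\label{Thm_main}
Let $n\geq5$ and $2k<n$.
For every closed Riemannian manifold $N$ and every $\delta>0$ there is an $\eps=\eps(n,N,\delta)>0$ with the following property.
If $M$ is a closed $n$-manifold with $\Ric_k\geq-k$ and $f:M\to N$ is an $\eps$-submetry, then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $f$ is a $\delta$-fibration, and it is $\delta$-close to an approximate fibration;
\item the homotopy fiber $F$ of $f$ is finitely dominated, so $\chi(M)=\chi(F)\chi(N)$;
\item if $N$ is a circle, $n\geq6$ and $\Wh(\pi_1M)=0$, then $f$ is homotopic to the projection of a smooth fiber bundle.
\end{enumerate}
\end{Theorem}

Let us explain why the theorem fails for $k\geq\lfloor n/2\rfloor+2$.
Write $n=i+j+1$ with $2\leq i,j\leq\lfloor n/2\rfloor$, and let $D\subset\IS^{j+1}$ be a ball of small radius $R$.
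By the surgery theorem of~\cite{ReiserWraith}, for all sufficiently small $r$ one can replace $\IS^i(r)\times D\subset\IS^i(r)\times\IS^{j+1}$ by $D^{i+1}\times\IS^j$, keeping $\Ric_k>0$ and leaving the metric elsewhere unchanged.
The result is a metric on $\IS^n$.
The new piece has $\Ric>0$ and its boundary has mean curvature $j\cot R$, so all its points are within distance $O(R)$ of its boundary.
Hence the projections of the two pieces to their second factors define an $O(R+r)$-submetry $\IS^n\to\IS^{j+1}$.
This map misses the interior of $D$.
Its homotopy fiber is therefore $\IS^n\times\Omega\IS^{j+1}$, which is not finitely dominated.

\medskip

The fibers of $f$ in Theorem~\ref{Thm_main} need not be small.
We can therefore apply it to the Albanese map.

\begin{Corollary}\label{Cor_almost}
For every $n\geq5$ there is an $\eps>0$ such that the following holds.
Let $M$ be a closed $n$-manifold with $\diam(M)^2\Ric_k\geq-\eps$, where $2k<n$.
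Then a finite cover of $M$ admits an approximate fibration over the torus of dimension $b_1(M)$.
If $\pi_1M$ is infinite, then $\chi(M)=0$ and, for $n\geq6$, a finite cover of $M$ is a smooth fiber bundle over the circle.
\end{Corollary}

\medskip

Our last result concerns open manifolds.
Abresch--Gromoll~\cite{AbreschGromoll}, for $k=n-1$, and Shen~\cite{Shen} proved that $\Ric_k\geq0$ implies finite topological type if the diameter growth is $o(r^{1/(k+1)})$ and the sectional curvature is bounded below.
Without the last assumption, Sormani~\cite{Sormani} showed that small linear diameter growth and $\Ric\geq0$ imply that $\pi_1$ is finitely generated.
However, Menguy~\cite{MenguyVolume,MenguyDiameter} found manifolds with $\Ric>0$ and infinite second Betti number, both with Euclidean volume growth and with bounded diameter growth.
This cannot happen for $2k<n$.
Recall that an end is \emph{tame} if it has arbitrarily small finitely dominated neighborhoods and its fundamental group is stable.

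\begin{Theorem}\label{Thm_open}
Let $n\geq5$ and $2k<n$, and let $M$ be a complete noncompact $n$-manifold with $\Ric_k\geq0$.
Let $\RR$ be the union of all rays starting at a point $p\in M$, and suppose that
\begin{equation}\label{eq_rays}
 \limsup_{x\to\infty}\frac{d(x,\RR)}{d(x,p)}<\frac1{4000(k+1)}.
\end{equation}
Then $M$ is finitely dominated, its ends are tame, and $M\times\IS^1$ is diffeomorphic to the interior of a compact manifold.

Condition~\eqref{eq_rays} holds if $\diam\partial B(p,r)=o(r)$ or if $M$ has Euclidean volume growth.
In the latter case, and for $n\geq6$, the universal cover of $M$ is itself diffeomorphic to the interior of a compact manifold.
\end{Theorem}

\section{Proof}

For a symmetric bilinear form $S$ on a tangent space, let $\sigma(S)$ be the sum of its $k+1$ smallest eigenvalues.
This is the minimum of the traces of $S$ on $(k+1)$-planes, so $\sigma$ is superadditive.
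If $\sigma(S)>0$, then $S$ has at most $k$ nonpositive eigenvalues.
Suppose that $e$ is an eigenvector of $S$ with nonnegative eigenvalue and that $\tr_PS\geq c$ for all $k$-planes $P\perp e$.
Then the eigenvalues on $e^\perp$ other than the $k$ smallest are at least $c/k$, and hence
\begin{equation}\label{eq_algebra}
 \sigma(S)\geq\min\{c,(k+1)c/k\}.
\end{equation}
A \emph{subjet} of a function $u$ at $x$ is a pair $(\xi,S)$ such that
\[
 u(\exp_xV)\geq u(x)+\langle\xi,V\rangle+\tfrac12S(V,V)+o(|V|^2).
\]
We first record two standard facts in the form in which we need them.
In both, $M$ is complete.

\begin{Lemma}\label{Lem_comparison}
Suppose that $\Ric_k\geq-kH$ with $H\geq0$.
Let $A\subset M$ be closed, let $d_A(x)>D>0$, and let $v$ be the initial vector of a unit speed shortest geodesic $\gamma$ from $x$ to $A$.
Then $-d_A$ has a subjet $(v,S)$ at $x$ with
\[
 \sigma(S)\geq-(k+1)\Big(\frac1D+\frac{HD}3\Big).
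\]
For fixed $D$ and for $x$ in a compact set, $|S|$ and the error term are bounded uniformly in $x$, $v$ and $A$.
\end{Lemma}

\begin{proof}
Extend $V\in T_xM$ by parallel transport along $\gamma$ and let $V^\perp$ be its normal part.
The curve $s\mapsto\exp_{\gamma(s)}((1-s/D)V)$, $s\in[0,D]$, joins $\exp_xV$ to $\gamma(D)$.
The first and second variation formulas for its length give the subjet $(v,S)$ with
\[
 S(V,V)=-\frac{|V^\perp|^2}D+\int_0^D\Big(1-\frac sD\Big)^2R(V^\perp,\gamma',\gamma',V^\perp)\,ds.
\]
Now apply~\eqref{eq_algebra} with $e=v$.
The uniformity holds because the length depends smoothly on $(x,v,V)$ for small $V$.
\end{proof}

Fix a nonnegative radial function $\beta\in C_c^\infty(\IR^n)$ with integral $1$.
For a locally Lipschitz function $u$ and $\zeta>0$ set
\[
 u_\zeta(x):=\int_{T_xM}u(\exp_x\zeta w)\beta(w)\,dw.
\]
Near any compact set, $u_\zeta$ is smooth for small $\zeta$ and converges uniformly to $u$ as $\zeta\to0$.

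\begin{Lemma}\label{Lem_smoothing}
Let $Z$ be a compact subset of an open set $O\subset M$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X$ is a smooth vector field and $du(X)\geq c$ almost everywhere on $O$, then $du_\zeta(X)\geq c-o(1)$ on $Z$.
\item If at every point of $O$ the function $u$ has a subjet $(\xi,S)$ with $\sigma(S)\geq c$ and $|S|\leq C$, then $\sigma(\nabla^2u_\zeta)\geq c-o(1)$ on $Z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\gamma$ be a geodesic with $\gamma(0)\in Z$.
Extend $w$ by parallel transport and put $\gamma_w(s):=\exp_{\gamma(s)}\zeta w$, so that $u_\zeta\circ\gamma=\int(u\circ\gamma_w)\beta(w)\,dw$.
The velocity of $\gamma_w$ differs from the parallel translate of $\gamma'$ by $O(\zeta)$, and its acceleration is $O(\zeta)$.
Differentiation under the integral gives~(a).

In case~(b), the lower symmetric second derivative of $u\circ\gamma_w$ is bounded below by a uniform constant.
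So these functions are uniformly semiconvex, and Fatou's lemma applies to their second difference quotients.
Take $k+1$ geodesics with a common starting point and orthonormal initial vectors.
For each $w$, the subjet at $\exp_{\gamma(0)}\zeta w$ shows that the sum of the $k+1$ quotients has lower limit at least $c-O(\zeta)$.
This proves~(b).
\end{proof}

The following is our replacement for the isotopy lemma.
An isotopy will always be a smooth family of diffeomorphisms $h_t$, $t\in[0,1]$, with $h_0=\operatorname{id}$.

\begin{Proposition}\label{Prop_isotopy}
Let $M$ be a complete $n$-manifold with $\Ric_k\geq-k\la^{-2}$.
Let $A\subset M$ be compact and $B\subset M$ closed, both nonempty, and set $\rho:=d_A$ and $L:=d(A,B)$.
Let $\la<a<b<L-\la$, and suppose that
\[
 d_A+d_B-L<\eta\leq\frac{\la}{200(k+1)}\qquad\text{on }Z:=\{a\leq\rho\leq b\}.
\]
\begin{enumerate}[label=\textup{(\alph*)}]
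\item There are continuous functions $\varphi^\pm$ on $M$ with $|\varphi^\pm-\rho|<2\eta$ that are smooth Morse functions near $Z$.
The critical points in $Z$ have index at most $k$ for $\varphi^-$ and at least $n-k$ for $\varphi^+$.
\item If $2k<n$, then there is an isotopy $h_t$, supported in $\{a<\rho<b\}$, with
\[
 h_1(\{\rho\leq b-10\eta\})\subset\{\rho<a+10\eta\}.
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
After rescaling, $\la=1$.
Set $E:=L-d_A-d_B\leq0$, and choose a bounded open neighborhood $U$ of $Z$ on which $d_A,d_B>1$ and $E>-\eta$.
By Lemma~\ref{Lem_comparison} with $D=\frac12$, wherever $d_A,d_B>\frac12$ both $-d_A$ and $-d_B$ have subjets with
\begin{equation}\label{eq_loss}
 \sigma(S)\geq-3(k+1).
\end{equation}
Let $K:=12(k+1)$, and define $\kappa:[0,\infty)\to[0,\infty)$ by
\[
 \kappa(0)=0,\qquad\kappa'(t)=\max\{\tfrac12-Kt,\tfrac14\}.
\]
Consider the envelope
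\[
 \hat E(x):=\max_{y\in M}\big(E(y)-\kappa(d(x,y))\big).
\]
It is $\frac12$-Lipschitz and satisfies $E\leq\hat E\leq0$.

\begin{Claim}\label{Cl_convex}
At every $x\in U$ with $\hat E(x)>E(x)$, the function $\hat E$ has a subjet $(\hat\xi,\hat S)$ with $\sigma(\hat S)\geq5(k+1)$, and $|\hat S|$ is bounded independently of $x$.
\end{Claim}

\begin{proof}
Let $y$ realize the maximum and set $t:=d(x,y)>0$.
Since $t/4\leq\kappa(t)\leq E(y)-E(x)<\eta$, we have $t<4\eta<1/(4K)$.
So $\kappa''=-K$ near $t$, and $d_A(y),d_B(y)>\frac12$.
By~\eqref{eq_loss}, $E$ has a subjet $(\xi,S)$ at $y$ with $\sigma(S)\geq-6(k+1)$.

Let $\gamma:[0,\infty)\to M$ be a unit speed geodesic with $\gamma(0)=x$ and $\gamma(t)=y$.
As $\kappa$ is increasing, $E(\gamma(s))-\kappa(s)\leq\hat E(x)$ for all $s$, with equality at $s=t$.
Hence $S(\gamma'(t),\gamma'(t))\leq-K$.
It follows that for every $k$-plane $P\perp\gamma'(t)$,
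\begin{equation}\label{eq_gain}
 \tr_PS\geq\sigma(S)+K\geq6(k+1).
\end{equation}

We now transfer this bound to $x$.
Write $V\in T_xM$ as $V^\perp+\nu\gamma'(0)$ and extend $V^\perp$ by parallel transport.
The curve
\[
 s\longmapsto\exp_{\gamma(s)}\big(V^\perp(s)+\nu(1-s/t)\gamma'(s)\big),\qquad s\in[0,t],
\]
joins $\exp_xV$ to $y_V:=\exp_yV^\perp(t)$.
By the variation formulas its length is
\[
 t-\nu-\tfrac12I(V,V)+o(|V|^2),\qquad I(V,V):=\int_0^tR(V^\perp,\gamma',\gamma',V^\perp)\,ds.
\]
Using $y_V$ as a competitor for $\hat E(\exp_xV)$, we obtain a subjet of $\hat E$ at $x$ with
\[
 \hat S(V,V)=S(V^\perp(t),V^\perp(t))+\kappa'(t)I(V,V)+K\nu^2.
\]
This form is uniformly bounded, since $U$ is bounded.
It has $\gamma'(0)$ as an eigenvector with eigenvalue $K$.
By~\eqref{eq_gain} and $\Ric_k\geq-k$, its trace on any $k$-plane orthogonal to $\gamma'(0)$ is at least $6(k+1)-kt/2\geq5(k+1)$.
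The claim follows from~\eqref{eq_algebra}.
\end{proof}

Set $u:=-d_A+\hat E$.
By the claim and~\eqref{eq_loss}, on the open set $U\cap\{\hat E>E\}$ the function $u$ has uniformly bounded subjets with $\sigma\geq2(k+1)$.

Next let $x\in Z$ be a point with $\hat E(x)=E(x)$.
Then $E(y)\leq E(x)+\frac12d(x,y)$ for all $y$.
If $v$ and $w$ are unit initial vectors of shortest geodesics from $x$ to $A$ and $B$, then $v+w$ is the first order part of a subjet of $E$ at $x$.
So $|v+w|\leq\frac12$, which means that $\langle v,-w\rangle\geq\frac78$.
Fix $w$ and extend $-w$ to a smooth unit vector field $X$ near $x$.
Since limits of shortest geodesics are shortest, the derivative of $-d_A$ along $X$ is at least $\frac34$ almost everywhere near $x$.
As $\hat E$ is $\frac12$-Lipschitz, $du(X)\geq\frac14$ almost everywhere there.

By Lemma~\ref{Lem_smoothing}(a), the compact set $Z\cap\{\hat E=E\}$ therefore has a fixed open neighborhood in which $u_\zeta$ has no critical points for small $\zeta$.
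On the rest of $Z$, Lemma~\ref{Lem_smoothing}(b) gives $\sigma(\nabla^2u_\zeta)>0$.
So at each point of $Z$ the gradient is nonzero or $\sigma$ of the Hessian is positive.
This condition is open in $C^2$, and hence a small perturbation of $u_\zeta$ is a Morse function whose critical points in $Z$ have index at most $k$.
Exchanging the roles of $A$ and $B$, we obtain such an approximation of $u':=L-d_B+\hat E$ as well.
On $U$ we have $|-u-\rho|=|\hat E|<\eta$ and $|u'-\rho|=|E+\hat E|<2\eta$.
Let $\varphi^+$ and $\varphi^-$ be the approximations of $-u$ and $u'$, interpolated to $\rho$ outside a neighborhood of $Z$.
This proves~(a).

For~(b) we may assume that $b-a\geq20\eta$, as otherwise the identity will do.
Choose regular values $a^\pm,b^\pm$ of $\varphi^\pm$ with
\[
 a^--a,\ b-b^+\in(2\eta,3\eta),\qquad a^+-a,\ b-b^-\in(7\eta,8\eta).
\]
Then
\begin{equation}\label{eq_nested}
 \{\varphi^-\leq a^-\}\subset\{\varphi^+<a^+\},\qquad
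 \{\varphi^-\leq b^-\}\subset\{\varphi^+<b^+\},
\end{equation}
and the slabs $Z^\pm:=\{a^\pm\leq\varphi^\pm\leq b^\pm\}$ are compact subsets of $\{a<\rho<b\}$.
Multiply $-\nabla\varphi^\pm$ by a cutoff function that is supported in $\{a<\rho<b\}$ and equals $1$ on $Z^\pm$, and let $\Phi^\pm_t$ be the resulting flows.

The compact sets $\Phi^-_t(\{\varphi^-\leq b^-\})$ decrease to a compact set $C^-$ as $t\to\infty$.
The backward orbit of a point of $C^-\cap\{\varphi^->a^-\}$ stays in $Z^-$ and thus converges to a critical point.
So this part of $C^-$ lies in finitely many unstable manifolds, each of dimension at most $k$.
Let $C^+$ be the set of points of $\{\varphi^+\leq b^+\}$ whose forward orbit under $\Phi^+$ never enters $\{\varphi^+<a^+\}$.
It lies in $Z^+$ and in finitely many stable manifolds, each of dimension at most $n-(n-k)=k$.

Since $2k<n$, transversality and~\eqref{eq_nested} provide a small isotopy, supported in $\{a<\rho<b\}$, whose final map $g$ satisfies
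\[
 g(C^-)\subset\{\varphi^+<b^+\}\setminus C^+.
\]
By compactness, $\Phi^+_{t'}(g(C^-))\subset\{\varphi^+<a^+\}$ for some $t'$.
The same inclusion holds for a neighborhood of $C^-$.
So for large $t$ the map $h_1:=\Phi^+_{t'}\circ g\circ\Phi^-_t$ sends $\{\varphi^-\leq b^-\}$ into $\{\varphi^+<a^+\}$.
The first of these sets contains $\{\rho\leq b-10\eta\}$ and the second is contained in $\{\rho<a+10\eta\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
We may assume that $2\delta<\min\{1,\inj N\}$, and we set $s:=\delta/10$.
Since $N$ is doubling, there is a $Q=Q(N)$ such that, for every $\tau>0$, any $\tau$-separated subset of $N$ can be colored with $Q$ colors so that points of the same color are more than $4\tau$ apart.
Set $\tau:=s/(20Q)$ and suppose that
\[
 64\eps\leq\tau,\qquad6\eps\leq\frac s{200(k+1)}.
\]
For $y\in N$ write $r_y:=d(f(\cdot),y)$.
For $c=0,\ldots,Q$ put $a_c:=3s+6c\tau$ and $b_c:=7s+6c\tau$.

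\begin{Claim}\label{Cl_pull}
For every $y\in N$ and every $c$ there is an isotopy of $M$, supported in $\{a_c<r_y<b_c\}$, whose final map sends $\{r_y\leq b_c-\tau\}$ into $\{r_y<a_c+\tau\}$.
\end{Claim}

\begin{proof}
Let $A:=\{r_y\leq s\}$ and $B:=\{r_y\geq9s\}$.
These sets are nonempty, because iterating~(S2) shows that $f(M)$ is $\eps$-dense.
Given $x$, apply~(S2) to the points at distance $s-\eps$ and $9s+\eps$ from $y$ on a geodesic that runs minimally from $y$ to $f(x)$.
This gives
\[
 d_A\leq r_y-s+2\eps\ \text{ if }s\leq r_y\leq1,\qquad
 d_B\leq9s-r_y+2\eps\ \text{ if }s\leq r_y\leq9s.
\]
From~(S1) we get $d_A\geq\min\{1,r_y-s-\eps\}$ and $d(A,B)\geq8s-\eps$.
Set $a:=a_c-s+2\eps$ and $b:=b_c-s-2\eps$.
On $\{a\leq d_A\leq b\}$ we then have $|d_A-(r_y-s)|\leq2\eps$, hence $a_c\leq r_y\leq b_c$, and $d_A+d_B-d(A,B)\leq5\eps$.
So Proposition~\ref{Prop_isotopy}(b) applies with $\la=s$ and $\eta=6\eps$.
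The claim follows, because $10\eta+4\eps\leq\tau$.
\end{proof}

We next make these isotopies depend continuously on $y$.
Take a maximal $\tau$-separated set $\{y_i\}\subset N$, colored by $1,\ldots,Q$ as above.
Let $h^i_t$ be the isotopy of Claim~\ref{Cl_pull} for $y_i$ and its color.
Choose continuous functions $\theta_i:N\to[0,1]$ that equal $1$ on $B(y_i,\tau)$ and are supported in $B(y_i,2\tau)$.
For a given $y$, each color has at most one index with $\theta_i(y)>0$.
Define $\Lambda_t(x,y)$, $t\in[0,1]$, by applying the corresponding maps $h^i_{t\theta_i(y)}$ to $x$ in order of increasing color.
Then $\Lambda$ is continuous and $\Lambda_0(x,y)=x$.
Moreover, if $r_y(x)\leq6s$, then
\begin{equation}\label{eq_Lambda}
 r_y(\Lambda_t(x,y))\leq8s\quad\text{for all }t,\qquad r_y(\Lambda_1(x,y))\leq4s.
\end{equation}
To see this, let $x_c$ be the point obtained after the first $c$ colors.
If $r_y(x_{c-1})\leq b_{c-1}+2\tau$ and $y_i$ has color $c$ with $\theta_i(y)>0$, then $r_{y_i}(x_{c-1})\leq b_c-2\tau$.
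As $h^i_t$ preserves $\{r_{y_i}<b_c\}$, we get $r_y(x_c)\leq b_c+2\tau$.
The first bound follows by induction.
For the second, take $t=1$ and an index $i$, of color $c$, with $\theta_i(y)=1$.
Then $r_{y_i}(x_c)<a_c+\tau$, so $r_y(x_c)<a_c+3\tau\leq4s$.
Any index $i'$ of color $c'>c$ with $\theta_{i'}(y)>0$ satisfies $r_{y_{i'}}(x_c)<a_c+5\tau<a_{c'}$.
So the remaining maps fix $x_c$, which proves~\eqref{eq_Lambda}.

Now let $\omega:[0,1]\to N$ be a path and let $x\in M$ satisfy $f(x)=\omega(0)$.
Using a partition of unity on the metric space of paths, choose $\ell=\ell(\omega)>0$ continuously in $\omega$ such that $d(\omega(t),\omega(t'))\leq s$ whenever $|t-t'|\leq\ell$.
Define $\td\omega:[0,1]\to M$ inductively by $\td\omega(0):=x$ and
\[
 \td\omega((j+t)\ell):=\Lambda_t\big(\td\omega(j\ell),\omega(j\ell)\big),\qquad t\in[0,1],\quad j=0,1,\ldots.
\]
By~\eqref{eq_Lambda} and induction, $d(f(\td\omega(j\ell)),\omega(j\ell))\leq5s$ for all $j$, and therefore $d(f\circ\td\omega,\omega)\leq9s<\delta$.
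Since $\td\omega$ depends continuously on $(x,\omega)$, the map $f$ is a $\delta$-fibration.

Chapman's theorem~\cite{Chapman} (see also~\cite[Theorem~3.18]{HughesKhan}) states that for $n\geq5$ there is a $\delta'=\delta'(n,N,\delta)>0$ such that every $\delta'$-fibration from a closed $n$-manifold to $N$ is $\delta$-close to an approximate fibration.
Applying the above with $\min\{\delta,\delta'\}$ in place of $\delta$ proves~(a).

For~(b), recall that $F$ consists of the pairs $(x,\omega)$ as above with $\omega(1)=y$, for a fixed $y$.
Choose a compact smooth domain $W\subset M$ with $\{r_y\leq\delta\}\subset W\subset\{r_y<2\delta\}$.
Map $F$ to $W$ by $(x,\omega)\mapsto\td\omega(1)$, and map $W$ to $F$ by pairing $x$ with the shortest geodesic from $f(x)$ to $y$.
The composition $F\to F$ is homotopic to the identity: at time $t$, pair $\td\omega(t)$ with the shortest geodesic from $f(\td\omega(t))$ to $\omega(t)$, parametrized on $[0,t]$ and followed by $\omega|_{[t,1]}$.
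So $W$ dominates $F$, and the product formula follows from the Serre spectral sequence.

In case~(c), part~(b) shows that $F$ has finitely many components.
After lifting $f$ to a finite cover of the circle, we may thus assume that it is surjective on $\pi_1$ and that the associated infinite cyclic cover of $M$ is finitely dominated.
For $n\geq6$, such a map is homotopic to a smooth bundle projection if and only if an obstruction in $\Wh(\pi_1M)$ vanishes~\cite{Farrell,SiebenmannTotal}.
\end{proof}

\section{The almost nonnegatively curved case}

\begin{proof}[Proof of Corollary~\ref{Cor_almost}]
Following Yamaguchi~\cite{Yamaguchi}, we use harmonic $1$-forms.
Rescale so that $\diam M=\mu$, where $\mu=\mu(n)$ is small; below, $C$ denotes constants that depend only on $n$.
If $\eps$ is small in terms of $\mu$, then $\Ric_k\geq-k$, and every harmonic $1$-form satisfies
\[
 \sup_M|\omega|^2\leq(1+\mu)\fint_M|\omega|^2.
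\]
This is Gallot's estimate, which follows from Bochner's formula and Moser iteration; see~\cite[Section~9.2]{Petersen}.

We may assume that $b:=b_1(M)\geq1$.
Choose a basis $\omega_1,\ldots,\omega_b$ of harmonic $1$-forms whose Gram matrix $G:=(\langle\omega_i,\omega_j\rangle)$ has average $I$.
Then $G\leq(1+\mu)I$ everywhere.
Since $G$ has rank at most $n$, taking traces gives $b\leq n$.
Moreover,
\[
 \fint_M\|G-I\|\leq\mu+\fint_M\tr\big((1+\mu)I-G\big)\leq C\mu.
\]
On the maximal free abelian cover $\hat M$, the forms $\omega_i$ integrate to a $(1+\mu)$-Lipschitz map $u:\hat M\to\IR^b$, which identifies the deck group with a lattice $\Gamma\subset\IR^b$.

Let $z\in\IR^b$ be a unit vector and let $X$ be the vector field dual to $\sum z_i\omega_i$.
Then $|X|\leq1+\mu$ and $du(X)=Gz$.
As $X$ is divergence free, its flow preserves the volume of $M$, so it has a trajectory $\gamma$ with $\int_0^2\|G-I\|(\gamma(t))\,dt\leq C\mu$.
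Any $x\in\hat M$ is within distance $\mu$ of a lift of $\gamma(0)$.
Following the lift of $\gamma$, we find for every $t\in[0,2]$ a point $x'$ with
\begin{equation}\label{eq_Albanese}
 d(x,x')\leq t+C\mu,\qquad|u(x')-u(x)-tz|\leq C\mu.
\end{equation}
After moving $x'$ by at most $\mu$, we may take it in the orbit of $x$.
Hence $\Gamma$ contains vectors $\gamma_1,\ldots,\gamma_b$ within distance $C\mu$ of the standard basis vectors.
They generate a subgroup $\Gamma'$ of finite index, and the linear map $T$ that sends them to the standard basis satisfies $\|T-I\|\leq C\mu$.
By~\eqref{eq_Albanese}, $T\circ u$ descends to a $C\mu$-submetry
\[
 f:M':=\hat M/\Gamma'\longrightarrow\IR^b/\IZ^b.
\]
There are only $n$ possible targets, so for small $\mu$ the first assertion follows from Theorem~\ref{Thm_main}(a).

Now suppose that $\pi_1M$ is infinite.
By Kapovitch--Wilking~\cite{KapovitchWilking}, for small $\eps$ it has a nilpotent subgroup of index at most $C$.
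The corresponding cover has diameter at most $C\diam M$, so after decreasing $\eps$ we may assume that $\pi_1M$ is nilpotent.
Then $b\geq1$, and $M'$ has a finite cover $M''$ with torsion-free nilpotent fundamental group.
The Whitehead group of such a group vanishes~\cite{FarrellHsiang}.
The covering map, followed by $f$ and a coordinate projection, is a $C\mu$-submetry $M''\to\IR/\IZ$.
So the remaining assertions follow from Theorem~\ref{Thm_main}(b) and~(c).
\end{proof}

\section{The noncompact case}

\begin{proof}[Proof of Theorem~\ref{Thm_open}]
Let $\rho:=d(p,\cdot)$, and for large $R$ let $A:=\{p\}$ and $B:=\{\rho\geq10R\}$.
By~\eqref{eq_rays}, on $\{2R\leq\rho\leq8R\}$ we have
\[
 d_A+d_B-10R\leq2d(\cdot,\RR)<\frac R{200(k+1)}.
\]
So Proposition~\ref{Prop_isotopy}(b) applies with $\la=R$.
Using it at the scales $R_j:=2^jR$, we obtain isotopies $h^j_t$, supported in $\{2R_j<\rho<8R_j\}$, with $h^j_1(\{\rho\leq7R_j\})\subset\{\rho<3R_j\}$.
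The diffeomorphism $g_j:=h^0_1\circ\ldots\circ h^j_1$ is supported in $\{2R<\rho<8R_j\}$ and satisfies
\begin{equation}\label{eq_inward}
 g_j(\{\rho\leq7R_j\})\subset\{\rho<3R\}.
\end{equation}

Run the isotopy $h^j$ during the time interval $[2^{-j-1},2^{-j}]$, for all $j\geq0$.
This defines a homotopy starting at the identity, because $h^i$ fixes $\{\rho\leq4R_j\}$ whenever $i>j$.
It is stationary on $\{\rho\leq2R\}$, preserves $\{\rho>2R\}$, and by~\eqref{eq_inward} ends at a map into $\{\rho<3R\}$.
So $M$, and every closed smooth neighborhood of an end whose boundary lies in $\{\rho<2R\}$, deforms within itself into a compact subset and is thus finitely dominated.

As $R$ is arbitrarily large, $M$ is inward tame.
By~\cite[Theorem~1.2]{GuilbaultTinsley}, an inward tame manifold without boundary has finitely many ends, each with semistable fundamental group.
For stability it remains to check that the inverse system of fundamental groups is pro-monomorphic.
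Suppose that a loop in $\{\rho\geq8R_j\}$ bounds a disk in $\{\rho\geq3R\}$.
The map $g_j^{-1}$ fixes the loop and, by~\eqref{eq_inward}, moves the disk into $\{\rho>7R_j\}$.
This is the required property, so the ends are tame.
By Siebenmann~\cite{SiebenmannThesis}, a tame end in dimension at least $6$ has a smooth collar if its finiteness obstruction vanishes, and the obstruction does vanish for a product with $\IS^1$.
This proves the first part of the theorem.

Every sphere $\partial B(p,r)$ meets $\RR$, so sublinear diameter growth implies~\eqref{eq_rays}.
Suppose now that $\vol B(p,r)=(\theta+o(1))r^n$ with $\theta>0$.
By Bishop--Gromov, $\vol B(x,r)\geq\theta r^n$ for all $x$ and $r$.
We recall the standard argument that the rays fill almost all of $M$.
Let $\RR_L$ be the union of the minimizing segments of length $L$ from $p$, and let $\Omega_L:=B(p,2L)\setminus B(p,L)$.
Volume comparison along each geodesic gives, for $r<L$,
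\[
 \frac{\vol(\RR_L\cap B(p,r))}{r^n}\geq\frac{\vol\Omega_L}{(2L)^n-L^n}.
\]
Letting $L\to\infty$, we get $\vol(\RR\cap B(p,r))\geq\theta r^n$.
So $B(p,r)\setminus\RR$ has volume $o(r^n)$, and hence $d(\cdot,\RR)=o(\rho)$.

For the last assertion, recall that $\pi_1M$ is finite~\cite{AndersonTopology}.
The universal cover also has Euclidean volume growth, so we may assume that $M$ is simply connected.
An open manifold of dimension at least $6$ with finitely generated homology that is simply connected at infinity is the interior of a compact manifold~\cite{BrowderLevineLivesay}.
It therefore suffices to find arbitrarily large compact domains with simply connected complement.
We construct them by averaging distance functions, in the manner of Perelman and Kapovitch~\cite{Kapovitch}; compare also~\cite{ReiserZarei}.

Fix a large $r$ and let $L>4r$.
On $B(p,2r)$ define
\[
 u:=L-d(\cdot,\{\rho\geq L\})+\frac1{250r}\fint_{\Omega_L}u_q^2\,dq,
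 \qquad u_q:=3r+d(p,q)-d(\cdot,q).
\]
Since $r\leq u_q\leq5r$, we have $\rho-2d(\cdot,\RR)\leq u\leq\rho+r/10$.
So $u<r/3$ on $B(p,r/5)$ and $u>2r/3$ on $\partial B(p,r)$.

Let $x\in B(p,2r)$, and let $v_q$ be the initial vector of the shortest geodesic from $x$ to $q$, which is unique for almost every $q$.
For a unit vector $z\in T_xM$, Bishop's inequality shows that the points $q\in\Omega_L$ with $|\langle v_q,z\rangle|\leq\alpha$ have volume at most $C(n)\alpha L^n$.
Since $\vol\Omega_L\geq\theta L^n$ for large $L$, it follows that
\[
 \fint_{\Omega_L}\langle v_q,z\rangle^2\,dq\geq c(n,\theta)>0.
\]
Apply Lemma~\ref{Lem_comparison} with $H=0$ and $D=L/2$ to all distance functions in the definition of $u$.
A subjet $(v_q,S_q)$ of $u_q$ gives a subjet of $u_q^2$ with second order part $2u_qS_q+2v_q\otimes v_q$, and these can be averaged because their error terms are uniform.
So on $B(p,2r)$ the function $u$ has uniformly bounded subjets with
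\[
 \sigma(S)\geq\frac{c(n,\theta)}{125r}-\frac{C(n)}L,
\]
which is positive for large $L$.

By Lemma~\ref{Lem_smoothing}(b), $u$ can be approximated on the closure of $B(p,r)$ by a Morse function with indices at most $k$.
Let $W$ be its sublevel set for a regular value close to $r/2$.
Then $W$ is a compact domain with $B(p,r/5)\subset W\subset B(p,r)$.
Turning the Morse function upside down, we see that $M$ is obtained from $M\setminus\operatorname{int}W$ by attaching handles of index at least $n-k\geq3$.
These change neither the number of components nor the fundamental group, so the complement of $W$ is simply connected.
\end{proof}

\end{document}
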